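# The Toral Degree of Symmetry of Exotic Spheres in $bP_{4k}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that an exotic $(4k-1)$-sphere ($k\ge2$) which bounds a parallelizable manifold admits no effective smooth action of a torus of rank $k+1$. Brieskorn's examples give each of these spheres an effective action of a torus of rank $k$, so its toral degree of symmetry is exactly $k$. In particular, no exotic $7$-sphere admits an effective $T^3$-action. No curvature condition is assumed.

## 0. Introduction

A classical problem in transformation groups is to decide how much symmetry an exotic sphere can have (see [BQ] for a recent account). We consider the *toral degree of symmetry* $\operatorname{rk}(\Sigma)$, the largest rank of a torus acting smoothly and effectively on $\Sigma$. Equivalently, it is the largest symmetry rank of a Riemannian metric on $\Sigma$. The standard $n$-sphere has $\operatorname{rk}=[\frac{n+1}2]$, and no homotopy $n$-sphere has more.

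Hsiang proved that a compact group acting effectively on an exotic $n$-sphere, $n\ge 40$, has dimension less than $\frac{n^2}8+1$ ([Hs]), and Straume refined this estimate ([St]). Such quadratic bounds do not restrict tori. Schultz, Lawson–Yau and Wiemeler found further obstructions for certain spheres which do not bound parallelizable manifolds ([Sc], [LY], [Wie]).

The best understood exotic spheres are those in $bP_{4k}$, the group of homotopy $(4k-1)$-spheres bounding parallelizable manifolds. Brieskorn's equations show that all of them have $\operatorname{rk}\ge k$ ([Bri]). We know of no published upper bound for them substantially better than $2k$. Our main result closes this gap.

**Theorem A.** *Let $k\ge 2$, and let $\Sigma$ be an exotic $(4k-1)$-sphere which bounds a parallelizable manifold. Then $\operatorname{rk}(\Sigma)=k$.*

The upper bound follows from a statement about integral homology spheres. If a homology $(4k-1)$-sphere bounds a compact manifold $Q$, then the rational classes $p_1(Q),\dots,p_{k-1}(Q)$ lift uniquely to $H^*(Q,\partial Q)$. So the decomposable Pontryagin numbers of $Q$ are defined. We call $Q$ *admissible* if it is spin and these numbers vanish. For example, a parallelizable $Q$ is admissible.

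**Theorem B.** *Let $k\ge2$, and let $\Sigma$ be a homology $(4k-1)$-sphere with an effective smooth $T^{k+1}$-action. Then the signature of any admissible manifold bounded by $\Sigma$ is divisible by $8\,|bP_{4k}|$.*

Theorem B also applies to the other elements of the group $\Theta_{4k-1}$ of homotopy spheres.

**Corollary C.** *Each coset of $bP_{4k}$ in $\Theta_{4k-1}$ contains at most one element with an effective smooth $T^{k+1}$-action, and such an element has vanishing Eells–Kuiper invariant. A homotopy $7$-sphere with an effective $T^3$-action, or a homotopy $11$-sphere with an effective $T^4$-action, is diffeomorphic to the standard sphere.*

The same threshold occurs in positive curvature. Wilking proved that a closed simply connected positively curved $(4k-1)$-manifold, $k\ge3$, of symmetry rank at least $k+1$ is homeomorphic to a sphere ([Wi]). By Theorem A it cannot be an exotic element of $bP_{4k}$. Similarly, the $7$-manifold in Theorem D of Fang–Rong [FR] is diffeomorphic to $S^7$. Positively curved exotic spheres with non-zero Eells–Kuiper invariant were recently constructed in [GG]. By Corollary C, every metric on them has symmetry rank at most $k$.

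Our method leaves two cases open.

**Problem 0.1.** The Kervaire $(4k+1)$-sphere admits an effective $T^{k+1}$-action. Is this rank maximal when the sphere is exotic?

**Problem 0.2.** Can a homotopy $n$-sphere which bounds no parallelizable manifold have $\operatorname{rk}>\frac n4+1$?

Let us describe the proof of Theorem B. It begins with a study of the singular set, as in [FR]. There the whole singular set of a torus action is shown to look like a skeleton of a linear model, and a missing face is then filled in by a cell in the orbit space. In [FR], positive curvature controls the singular set. Here Smith theory and the choice of a suitable subtorus take its place. (The use of subtori to simplify isotropy representations is also central in [KWW].) There are two ingredients.

(0.3.1) Some subtorus $K$ fixes a homology sphere $N$ which has codimension $2$ in each adjacent stratum. The orbit space of such a stratum is an acyclic manifold which fills in $N$ (Lemmas 2.1 and 2.2).

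(0.3.2) Using this filling, we construct an orbifold $W$ with boundary $\Sigma$. Its $K$-fixed set consists of the filling and of homology spheres with rationally trivial normal data (Lemma 3.2).

By localization, $W$ contributes nothing to the signature or to the decomposable characteristic numbers, and its singular strata contribute nothing to the index formula. We may therefore argue as Kervaire and Milnor do for a closed almost parallelizable manifold. For odd $k$ a last factor of $2$ requires a separate argument, since $W$ need not be spin.

The use of the mapping cylinder of an orbit map as a coboundary goes back to [AS, §7]. Orbifold coboundaries and Seifert fibrations were used to compute invariants of this type in [FF] and [Go]. A mapping cylinder closed off over the fixed set is used for semifree $S^3$-actions in [GG] and the work cited there.

Section 1 lists the known results that we need. Section 2 describes the singular set near $N$, and Section 3 constructs $W$. Section 4 computes the characteristic numbers. Section 5 proves Theorem B, and Section 6 proves Theorem A and Corollary C.

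## 1. Preliminaries

All actions are smooth, and a *homology sphere* is a closed smooth manifold with the integral homology of a sphere. For a character $b$ of a torus, $\mathbb C_b$ is the corresponding representation. We write $D(U)$ and $S(U)$ for the unit disc and sphere of a representation $U$.

### a. Homotopy spheres

Let $\beta_k=|B_{2k}|$ be the $k$-th Bernoulli number, and write $\beta_k/4k=m_k/d_k$ in lowest terms. Then $m_k$ is odd. Put $\epsilon_k=1$ for even $k$ and $\epsilon_k=2$ for odd $k$, and let
$$\sigma_k=\epsilon_k\,2^{2k+1}(2^{2k-1}-1)\,m_k .$$

**Theorem 1.1 ([KM], [Qu]).** *For $k\ge2$, the group $bP_{4k}$ is cyclic of order $\sigma_k/8$. A homotopy sphere bounding a parallelizable $4k$-manifold $Q$ is standard if and only if $\sigma_k$ divides $\operatorname{sign}(Q)$. Moreover, $\Theta_7=bP_8$ and $\Theta_{11}=bP_{12}$.*

**Theorem 1.2 ([Bri]).** *For $k\ge 2$, every element of $bP_{4k}$ is the link of a singularity $z_0^{6d-1}+z_1^3+z_2^2+\dots+z_{2k}^2=0$ with $d\ge1$.*

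The next result is needed only for Corollary C.

**Theorem 1.3 ([Bru]).** *For $k\ge2$, every homotopy $(4k-1)$-sphere bounds an admissible manifold.*

### b. Torus actions on homology spheres

**Theorem 1.4 ([Bo], [Br]).** *Let a torus $T$ of positive rank act on an odd-dimensional homology sphere.*

*(1.4.1) The fixed set of a subtorus is empty or an odd-dimensional homology sphere. In particular, it is connected.*

*(1.4.2) For a prime $p$, the fixed set of a subgroup $\mathbb Z_p$ is empty or a mod $p$ homology sphere.*

*(1.4.3) Some subtorus of corank one has a fixed point.*

**Lemma 1.5.** *Let $N$ be a homology sphere of positive dimension.*

*(1.5.1) Suppose that $N$ is a submanifold of codimension at least $2$ in a homology sphere, and let $E$ be the complement of an open tube around $N$. Then the inclusion of a normal sphere of $N$ into $E$ is an isomorphism on homology.*

*(1.5.2) If $T$ acts on $N$ and $\dim N\ge3$, then every $T$-equivariant complex line bundle over $N$ is isomorphic to some $N\times\mathbb C_b$.*

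*(1.5.3) If $\dim N=3$ and $T$ acts on $N$ with a $2$-dimensional orbit, then $N$ is equivariantly diffeomorphic to $S(\mathbb C_b\oplus\mathbb C_{b'})$ for independent characters $b,b'$. In particular, there are exactly two circle orbits, with isotropy groups $\ker b$ and $\ker b'$.*

*Proof.* The first statement is Alexander duality. Equivariant line bundles are classified by $H^2_T(N;\mathbb Z)$ ([HY]), which equals $H^2(BT;\mathbb Z)$ if $\dim N\ge3$. This gives the second. The third follows from the classification of $T^2$-actions on $3$-manifolds ([Ne]). ∎

### c. Orbifolds

From here on, cohomology has real coefficients unless others are indicated.

**Theorem 1.6 (Localization, [Me]).** *Let a torus $K$ act on a compact oriented orbifold $V$, and let $y\in H_K^*(V,\partial V)$. Then*
$$\int_V y=\sum_F\frac1{d_F}\int_F\frac{y|_F}{e_F}.$$
*Here $F$ runs over the fixed components, $e_F$ is the equivariant normal Euler class, and $d_F$ is the order of the generic orbifold group along $F$.*

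The case with boundary follows from the closed case by extending $y$ by zero to the double of $V$.

**Theorem 1.7 (Index theorem, [Ka1], [Ka2]).** *On a closed oriented orbifold, the index of the signature operator, or of a twisted spin$^c$ Dirac operator, is the usual Atiyah–Singer integral plus a sum of integrals over the twisted sectors. The integrand on the sector of an element $g$ is, up to a constant factor, that of the Atiyah–Segal–Singer fixed point formula for $g$. The index of the signature operator is the signature of the underlying space.*

We need only the general form of the extra integrands. Each is a power series, with constant coefficients, in the characteristic classes of the tangent bundle of the sector and of the $g$-eigenbundles of the normal, determinant and twisting bundles.

## 2. The Singular Structure Near a Fixed Sphere

In Sections 2–5, $\Sigma$ is a homology $(4k-1)$-sphere, $k\ge2$, with an effective action of a torus $T$ of rank $k+1$.

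Consider the subtori $K\subset T$ of corank $f\ge1$ such that
$$\dim\Sigma^K\ge 4f-3 .$$
By (1.4.3) there is one with $f=1$. We fix one for which $f$ is maximal, and put $N=\Sigma^K$. Since $4f-3\le4k-1$, we have $f\le k$. Thus $K$ is non-trivial and $N\ne\Sigma$.

Let $a_1,\dots,a_r$ be the weights of $K$ on the normal space of $N$. Let $H_i=\ker a_i$, let $K_i$ be its identity component, and put $\Sigma_i=\Sigma^{K_i}$.

**Lemma 2.1 (Local singular structure).**

*(2.1.1) $\dim N=4f-3$, and so $r=2k-2f+1$.*

*(2.1.2) The weights $a_i$ are pairwise linearly independent, and $N$ has codimension $2$ in each homology sphere $\Sigma_i$.*

*(2.1.3) No four of the weights lie in a common plane.*

*(2.1.4) The one-dimensional $K$-orbits form the disjoint union of the sets $\Sigma_i-N$.*

*Proof.* By the maximality of $f$ and (1.4.1), subtori of corank $f+1$ and $f+2$ have fixed sets of dimension at most $4f-1$ and $4f+3$ respectively.

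Suppose that exactly $t$ weights are proportional to $a_i$. Then $\dim N+2t=\dim\Sigma_i\le4f-1$. Hence $t=1$ and $\dim N=4f-3$. If $t$ weights span a plane, then the identity component of their common kernel has corank $f+2$. Hence $4f-3+2t\le 4f+3$, and $t\le3$.

Finally, let a subtorus $K'$ of corank one in $K$ fix a point outside $N$. Since $\Sigma^{K'}$ is connected and contains $N$, the group $K'$ fixes a non-zero normal vector of $N$. So $K'=K_i$ for a unique $i$. ∎

Fix a $T$-invariant metric and a small tube around $N$. Let $E$ be the complement of the open tube, and put $E_i=E\cap\Sigma_i$.

**Lemma 2.2 (Filling).** *The group $H_i$ acts trivially on $\Sigma_i$, and $K/H_i$ acts freely on $E_i$. The orbit space $P_i=E_i/K$ is a compact acyclic $T$-manifold with boundary $N$, on which $K$ acts trivially.*

*Proof.* The group $H_i$ fixes $N$ and its normal bundle in the connected manifold $\Sigma_i$, so it fixes $\Sigma_i$. The circle $K/H_i$ rotates this normal bundle with weight one. Therefore $N$ is a component of the fixed set of each $\mathbb Z_p\subset K/H_i$. By (1.4.2) this fixed set is connected, so it equals $N$.

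Thus $E_i\to P_i$ is a principal circle bundle, and $\partial P_i=N$. By (1.5.1), the inclusion of a fibre into $E_i$ is an isomorphism on integral homology. The Gysin sequence then shows that $P_i$ is acyclic over $\mathbb Z$. ∎

When $f=1$, the sphere $N$ is a circle, and we need more precise information.

**Lemma 2.3.** *If $f=1$, then there are characters $b_0,\dots,b_r$ of $T$, any three of them linearly independent, with the following properties.*

*(2.3.1) For $1\le i\le r$, there is an equivariant diffeomorphism $\Sigma_i\cong S(\mathbb C_{b_0}\oplus\mathbb C_{b_i})$ which takes $N$ to $S(\mathbb C_{b_0})$.*

*(2.3.2) Let $O_i\subset\Sigma_i$ be the circle orbit corresponding to $S(\mathbb C_{b_i})$. The slice representation of $\ker b_i$ at $O_i$ is $\bigoplus_{l\ne i}\mathbb C_{b_l}$, where $0\le l\le r$.*

*Proof.* Every subtorus of corank two has a fixed set of dimension at most $3$. It follows that $\Sigma^T=\emptyset$. Otherwise, two independent weights at a fixed point would give such a subtorus with a fixed set of dimension at least $5$.

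So $N$ is an orbit $O_0=T/\ker b_0$. Since $K$ acts non-trivially on $\Sigma_i$, the torus $T$ has a $2$-dimensional orbit there, and (1.5.3) gives (2.3.1). We have $b_0|_K=1$ and $b_i|_K=a_i^{\pm1}$, so the characters $b_0,\dots,b_r$ are pairwise independent.

For $i\ne l$, let $K_{il}$ be the identity component of $\ker b_i\cap\ker b_l$. Its fixed set is connected and contains $O_i$ and $O_l$, so it is a homology $3$-sphere. The action of $T$ on it has a kernel of corank two. By (1.5.3) it is $S(\mathbb C_{b_i}\oplus\mathbb C_{b_l})$.

This sphere contains no third circle orbit, so any three of the characters are independent. It also shows that $\mathbb C_{b_l}$ occurs in the slice representation at $O_i$. These $r$ subrepresentations are pairwise inequivalent, and $O_i$ has codimension $4k-2=2r$. This proves (2.3.2). ∎

The normal bundle of $N$ in $\Sigma$ is the sum of its normal bundles in the $\Sigma_i$. These are $T$-equivariant complex line bundles. We identify the $i$-th one with $N\times\mathbb C_{b_i}$, using (1.5.2) if $f\ge2$ and (2.3.1) if $f=1$. We may assume that $b_i|_K=a_i$. The tube around $N$ thus becomes
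$$N\times D(U),\qquad U=\mathbb C_{b_1}\oplus\dots\oplus\mathbb C_{b_r}.$$

## 3. Construction of a Coboundary

### a. Filling in the fixed sphere

Put $P=P_1$, and define the $T$-manifold
$$W_0=\Sigma\times[0,1]\ \cup\ P\times D(U).$$
Here $\partial P\times D(U)$ is attached to the tube in $\Sigma\times\{1\}$, and corners are smoothed. The boundary of $W_0$ consists of $\Sigma$ and the connected manifold
$$M=E\cup (P\times S(U)).$$

The torus $K$ has no fixed point in $M$. By (2.1.2) and (2.1.4), its one-dimensional orbits in $M$ form the disjoint submanifolds
$$Y_i=E_i\cup(P\times S(\mathbb C_{b_i})).$$
By Lemma 2.2, $K/H_i$ acts freely on $Y_i$, and $Y_i/K=P_i\cup_NP$ is a homology $(4f-2)$-sphere.

If $r>1$, choose a circle in $K_i$ on which every $a_l$, $l\ne i$, is non-trivial. It defines an invariant complex structure on the normal bundle of $Y_i$ in $M$. This bundle then splits according to the characters of $H_i$. We call the summands the *weight bundles* of $Y_i$. If $r=1$, there are none.

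**Lemma 3.1.**

*(3.1.1) Every weight bundle has complex rank at most $2$.*

*(3.1.2) If $f=1$, then $Y_i\cong S(\mathbb C_{b_i})\times S^2$, with $T$ rotating $S^2$ through $b_0$. Every weight bundle has degree zero on $\{1\}\times S^2$.*

*(3.1.3) The manifold $W_0$ is spin.*

*Proof.* (3.1.1) Over $P\times S(\mathbb C_{b_i})$, the normal space of $Y_i$ is $\bigoplus_{l\ne i}\mathbb C_{a_l}$. The weights $a_l$ which contribute to one weight bundle lie in a common plane with $a_i$. By (2.1.3) there are at most two of them.

(3.1.2) By (2.3.1), $E_i\cong S(\mathbb C_{b_i})\times D(\mathbb C_{b_0})$ and $P\cong D(\mathbb C_{b_0})$. This gives the description of $Y_i$.

The group $G=\ker b_i$ preserves $\{1\}\times S^2$, and its identity component rotates this sphere non-trivially. One pole lies in $O_i$ and the other in $\{0\}\times S(\mathbb C_{b_i})$. At both poles, the normal space of $Y_i$ is the real $G$-representation $\bigoplus_{l\ne0,i}\mathbb C_{b_l}$. At the first pole this is (2.3.2), and at the second it holds by construction.

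The complex structure and the splitting are defined by subgroups of $G$. So each weight bundle has isomorphic complex $G$-representations at the two poles. Its determinant bundle has the same weight at both poles, and therefore has degree zero.

(3.1.3) The groups $H_q(W_0,\Sigma;\mathbb Z)=H_q(P,N;\mathbb Z)$ vanish except for $q=4f-2$. So $W_0$ is orientable, and it is spin if $f\ge2$. If $f=1$, then $H_2(W_0;\mathbb Z)$ is generated by the sphere $\{1\}\times S^2\subset Y_1$, which passes once over the handle. By (3.1.2), $w_2(W_0)$ vanishes on this sphere. ∎

### b. Closing off the new boundary

Choose a circle $C\subset K$ on which every $a_i$ is non-trivial. Then $\Sigma^C=N$, so $C$ acts locally freely on $M$. Let $g\in C$ act on $M\times D^2$ by $(y,z)\mapsto(g^{-1}y,gz)$, and put
$$B=M/C,\qquad Z=(M\times D^2)/C,\qquad W=W_0\cup_MZ .$$
Here $M$ is identified with $\partial Z$ by $y\mapsto[y,1]$.

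Then $W$ is a compact oriented $T$-orbifold with boundary $\Sigma$, and its singular points lie in $B$. The space $Z$ is the disc bundle of an orbifold line bundle $L\to B$. The pull-back of $L$ to $Z$ has a $T$-invariant tautological section $\tau$, which vanishes exactly on $B$. Using $\tau$, we extend $L$ trivially over $W_0$.

The fixed components of $K$ in $W$ are the closed orbifolds
$$F_i=Y_i/C\subset B,$$
together with $(N\times[0,1])\cup(P\times\{0\})$. We denote the last component again by $P$. It is acyclic, and its boundary is $N\subset\Sigma$.

The weight bundles of $Y_i$ descend to $F_i$. The restriction of $TW$ to $F_i$ is the sum of $TF_i$, the weight bundles and $L$.

**Lemma 3.2.** *The $K$-equivariant Pontryagin classes of $TF_i$, and the $K$-equivariant Chern classes of the weight bundles and of $L|_{F_i}$, all lie in $H^0(F_i)\otimes H^*(BK)$.*

*Proof.* The Lie algebra of $K$ acts trivially on $TF_i$, and by scalars on each of the other bundles. It therefore suffices to show that the ordinary characteristic classes of positive degree vanish.

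The underlying space of $F_i$ is the homology sphere $Y_i/K$. Its dimension $4f-2$ is not divisible by $4$, so the Pontryagin classes vanish. If $f\ge2$, this dimension is at least $6$, and the Chern classes vanish by (3.1.1).

If $f=1$, the map $\{1\}\times S^2\to F_i$ is a homeomorphism of underlying spaces. The weight bundles pull back to bundles of degree zero by (3.1.2). The bundle $L$ pulls back to a trivial bundle, because it does so on $M$. ∎

## 4. Characteristic Numbers

Let $Q$ be an admissible manifold with boundary $\Sigma$, and form the closed oriented orbifold $X=W\cup_\Sigma Q$. Extend $L$ trivially over $Q$, and extend $\tau$ so that $|\tau|\ge1$ outside $Z$.

By (3.1.3), $W_0\cup Q$ is spin. Fix a spin structure on it, and hence on $M$. There are two cases.

(4.0.1) *The action of $C$ does not lift to the spin structure of $M$.* The rotation of $D^2$ does not lift either, so the diagonal action on $M\times D^2$ does. Then $X$ is a spin orbifold. We put $x=0\in H^2(X)$.

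(4.0.2) *The action of $C$ lifts.* Then $B$ is a spin orbifold, with spinor bundle $S_B$. The bundle $S_B\otimes\Lambda^*L$ defines a spin$^c$ structure on $Z$ with determinant $L$. On $\partial Z$, the section $\tau$ reduces it to the given spin structure. So $X$ is spin$^c$ with determinant $L$. We put $x=c_1(L)$.

In either case, let $\mathcal D$ denote the Dirac operator of $X$.

**Lemma 4.1.** $\operatorname{sign}(W)=0$.

*Proof.* Let $V$ be the union of $D(U)$ and the mapping cylinder of $S(U)\to S(U)/C$. This is a weighted projective space, with the real homology of $\mathbb CP^r$. The orbifold $W$ contains $R=P\times V$. By excision and deformation retraction,
$$H_*(W,R)\cong H_*\big(E/C,\ N\times S(U)/C\big).$$

By (1.5.1), the inclusion $S(U)\to E$ of a normal sphere is a homology isomorphism. It is $C$-equivariant and the actions are locally free, so $S(U)/C\to E/C$ is an isomorphism on real homology. Therefore
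$$H_q(W,R)\cong H_{q-(4f-2)}(\mathbb CP^{r-1}),\qquad H_q(R)\cong H_q(\mathbb CP^r).$$
Both vanish in odd degrees, which gives an exact sequence
$$0\to H_{2k}(R)\to H_{2k}(W)\to H_{2k}(W,R)\to0.$$

Since $r=2k-2f+1$, both outer groups have dimension one if $2f-1\le k$, and both vanish otherwise. The intersection form vanishes on $H_{2k}(R)$, because the copies of $V$ over distinct points of $P$ are disjoint. The form on $H_{2k}(W)$ is non-degenerate, because $\partial W$ is a homology sphere. So its signature is zero. ∎

**Lemma 4.2.** *Every monomial of degree $4k$ in $x,p_1(X),\dots,p_{k-1}(X)$ vanishes on $[X]$.*

*Proof.* Write the monomial as $y_1\cdots y_t$, where $t\ge2$ and each $y_l$ is $x$ or a Pontryagin class. For $2\le q\le4k-2$ we have
$$H^q(X)=H^q(W,\Sigma)\oplus H^q(Q,\Sigma).$$
So the number is the sum of the corresponding relative numbers of $W$ and $Q$. That of $Q$ is zero, since $Q$ is admissible and $x|_Q=0$.

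Let $y_l^K\in H_K^*(W)$ be the equivariant characteristic class corresponding to $y_l$. In degrees at most $4k-2$ we have $H_K^*(\Sigma)=H^*(BK)$. So $y_l^K|_\Sigma$ is a polynomial $q_l\in H^*(BK)$, and $y_l^K-q_l$ lifts to a class $\bar y_l\in H_K^*(W,\Sigma)$. This class refines the ordinary relative class of $y_l$.

Apply Theorem 1.6 to $\bar y_1\cdots\bar y_t$. Since $P$ is acyclic and meets $\Sigma$, each $\bar y_l$ restricts to zero in $H_K^*(P)=H^*(BK)$. As $t\ge2$, the product restricts to zero in $H_K^*(P,N)$, and $P$ contributes nothing.

On $F_i$, the product and the normal Euler class both lie in $H^0(F_i)\otimes H^*(BK)$, by Lemma 3.2. Since $\dim F_i>0$, this component contributes nothing either. ∎

**Lemma 4.3.** *For the signature operator, for $\mathcal D$ and for $\mathcal D\otimes T_{\mathbb C}X$, the twisted sectors contribute zero in Theorem 1.7.*

*Proof.* A twisted sector is a component of $M^g/C$ with $1\ne g\in C$. It is a closed orbifold on which $K$ acts. All the bundles in its integrand are $K$-equivariant, so we may evaluate the integral by Theorem 1.6. If the sector is not orientable, we first pass to its orientation cover.

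Every $K$-fixed component of the sector is some $F_i$ with $g\in H_i$. Since $g$ acts by a scalar on each weight bundle and on $L$, the following bundles restrict on $F_i$ to sums of $TF_i$, weight bundles, $L$ and their conjugates:

- the tangent bundle of the sector;
- the $g$-eigenbundles occurring in the integrand;
- the normal bundle of $F_i$ in the sector.

By Lemma 3.2, the localized integrand has form degree zero on $F_i$. Its integral vanishes because $\dim F_i>0$. ∎

**Proposition 4.4.** *The number $u=\langle p_k(X),[X]\rangle/(2k-1)!$ is an integer, and*
$$\operatorname{ind}\mathcal D=-\frac{m_k}{d_k}\,u,\qquad \pm\operatorname{sign}(Q)=2^{2k+1}(2^{2k-1}-1)\,\frac{m_k}{d_k}\,u .$$

*Proof.* By Lemma 4.3, the three indices are the integrals over $X$ of the Hirzebruch $L$-class, of $e^{x/2}\hat A(X)$, and of $e^{x/2}\hat A(X)\operatorname{ch}(T_{\mathbb C}X)$. By Lemma 4.2, only the terms in $p_k$ survive.

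The coefficients of $p_k$ in the $L$-class, in $\hat A$ and in $\operatorname{ch}(T_{\mathbb C}X)$ are respectively
$$\frac{2^{2k}(2^{2k-1}-1)\beta_k}{(2k)!},\qquad-\frac{\beta_k}{2\,(2k)!},\qquad\frac{(-1)^{k+1}}{(2k-1)!}.$$
Hence
$$(-1)^{k+1}u=\operatorname{ind}(\mathcal D\otimes T_{\mathbb C}X)-4k\operatorname{ind}\mathcal D$$
is an integer. The two formulas follow, since $\operatorname{sign}(X)=\pm\operatorname{sign}(Q)$ by Lemma 4.1. ∎

## 5. Proof of Theorem B

It remains to establish one parity statement.

**Theorem 5.1.** *If $k$ is odd, then $\operatorname{ind}\mathcal D$ is even.*

*Proof of Theorem B by assuming Theorem 5.1.* By Proposition 4.4, $m_ku/d_k$ is an integer, and by Theorem 5.1 it is divisible by $\epsilon_k$. Since $m_k$ is odd and prime to $d_k$, the integer $u$ is divisible by $\epsilon_kd_k$. The second formula of Proposition 4.4 now shows that $\sigma_k=8|bP_{4k}|$ divides $\operatorname{sign}(Q)$. ∎

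We use the convention $v\cdot v\cdot=-|v|^2$ for Clifford multiplication. In dimensions $8l+2$ and $8l+4$, the complex spinors carry an antilinear isometry $J$ with $J^2=-1$ which commutes with Clifford multiplication. It interchanges the half-spinor spaces in dimension $8l+2$ and preserves them in dimension $8l+4$ ([LM]).

The first lemma is a congruence of Rokhlin type (cf. [Zh] for manifolds). We give a proof because $X$ is an orbifold.

**Lemma 5.2.** *Suppose that $k$ is odd and that (4.0.2) holds. Let $\mathcal D_B$ be the Dirac operator of $B$. Then*
$$\operatorname{ind}\mathcal D\equiv\dim_{\mathbb C}\ker\mathcal D_B^+\pmod 2.$$

*Proof.* Let $S$ be the spinor bundle of $X$, with grading operator $\gamma$. The structure $J$ gives an antilinear map $S\to S\otimes L^{-1}$. Thus $\mu=\tau J$ is an antilinear endomorphism of $S$. It is skew-adjoint for the real inner product, commutes with $\gamma$ and with Clifford multiplication, and satisfies $\mu^2=-|\tau|^2$.

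For $s\ge0$, consider the real skew-adjoint elliptic operator
$$\mathcal E_s=i\mathcal D+s\mu .$$
It anticommutes with the complex structure $I=i\gamma$. We count dimensions over $\mathbb C$ using $I$.

On each eigenspace of $-\mathcal E_s^2$ with positive eigenvalue, $I$ and $\mathcal E_s$ define a quaternionic structure. So these eigenspaces have even dimension. It follows that the parity of the number of eigenvalues of $-\mathcal E_s^2$ below any positive level is independent of the level and of $s$. At $s=0$ it is the parity of $\operatorname{ind}\mathcal D$. We compute it for large $s$.

Give the total space of $L\to B$ a connection metric with flat fibres, and use this metric on $Z$. After changing $\mathcal D$ by a term of order zero, we may assume that $\mathcal D=\mathcal D_H+\mathcal D_V$ on $Z$. Here $\mathcal D_H$ is the horizontal lift of $\mathcal D_B$, and $\mathcal D_V$ is the fibrewise Dirac operator. The same formulas define a model for $\mathcal E_s$ on the whole total space of $L$.

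The section $\tau$ is horizontally parallel. So $i\mathcal D_H$ anticommutes with $\mathcal V_s=i\mathcal D_V+s\mu$, and in the model
$$-\mathcal E_s^2=\mathcal D_H^2-\mathcal V_s^2.$$
On a fibre with coordinate $z=z_1+iz_2$ and orthonormal frame $e_1,e_2$, we have
$$-\mathcal V_s^2=-\partial_1^2-\partial_2^2+s^2|z|^2-s(\theta_1+\theta_2),\qquad \theta_1=ie_1\cdot J,\quad\theta_2=-e_2\cdot J.$$

The maps $\theta_1,\theta_2$ are commuting symmetric involutions. Their product $ie_1e_2$ is the grading operator of $\Lambda^*L$. Hence the kernel of $\mathcal V_s$ is $e^{-s|z|^2/2}$ times the space $\{\theta_1=\theta_2=1\}$, and all other eigenvalues of $-\mathcal V_s^2$ are at least $2s$.

The space $\{\theta_1=\theta_2=1\}$ is the fixed space of $\theta_1$ in $S_B\otimes\Lambda^0L=S_B$. Since $\theta_1$ interchanges $S_B^+$ and $S_B^-$, this space projects $I$-linearly and isomorphically onto $S_B^+$. So below $2s$, the spectrum of the model is that of $\mathcal D_B^2$ on $S_B^+$, with multiplicities.

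On $X$ and in the model, the anticommutator of $i\mathcal D$ and $\mu$ is a bounded operator of order zero. Therefore
$$\|\mathcal E_s\psi\|^2\ge s^2\big\||\tau|\psi\big\|^2-cs\|\psi\|^2$$
for a constant $c$. Let $\psi$ be a unit vector in the span of the eigensections below a fixed level. Its norm on the set $\{|\tau|\ge\frac12\}$ is then $O(s^{-1/2})$.

Multiplication by a fixed cut-off function transfers such a $\psi$ from either space to the other. It changes $\|\psi\|$ by $O(s^{-1/2})$, and increases $\|\mathcal E_s\psi\|$ by at most $O(s^{-1/2})$. By the min-max principle, for each $l$ the $l$-th eigenvalue on $X$ converges to the $l$-th eigenvalue of $\mathcal D_B^2$ on $S_B^+$.

So for large $s$, exactly $\dim\ker\mathcal D_B^+$ eigenvalues lie below a small positive level. ∎

The estimate in the next proof is a version of Witten's approach [Wit] to the Atiyah–Hirzebruch vanishing theorem [AH].

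**Lemma 5.3.** *Let $B$ be a closed connected spin orbifold of dimension $d\equiv2\pmod 8$. Suppose that a torus $G$ of rank at least $3$ acts isometrically on $B$ with finite kernel. Then $\dim_{\mathbb C}\ker\mathcal D_B^+$ is even.*

*Proof.* After passing to a finite cover, we may assume that $G$ acts on the spinors. For $\xi$ in the Lie algebra of $G$, let $\hat\xi$ be the corresponding Killing field and $\mathcal L_\xi$ the Lie derivative of spinors. Put
$$A_\xi=\mathcal D_B+i\hat\xi\cdot{}.$$
This operator is self-adjoint, odd and $G$-equivariant, and $JA_\xi=A_{-\xi}J$.

*Step 1. There is an $s_0>0$ such that $A_\xi$ is injective on $\ker\mathcal L_\xi$ whenever $|\xi|\ge s_0$.*

Let $|\xi|=1$ and $\mathcal L_\xi\psi=0$, that is, $\nabla_{\hat\xi}\psi=\frac14d\hat\xi^\flat\cdot\psi$. The anticommutator of $\mathcal D_B$ and $\hat\xi\cdot$ is $d\hat\xi^\flat\cdot-2\nabla_{\hat\xi}$. So
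$$A_{s\xi}^2\psi=\mathcal D_B^2\psi+s^2|\hat\xi|^2\psi+\tfrac{is}2\,d\hat\xi^\flat\cdot\psi .$$
Let $h=\nabla\hat\xi$, and let $|h|_1$ be the sum of its singular values. Clifford multiplication by $d\hat\xi^\flat$ has norm at most $|h|_1$. By the Lichnerowicz formula,
$$\|A_{s\xi}\psi\|^2\ge\|\nabla\psi\|^2+\int_B\Big(s^2|\hat\xi|^2-\frac s2|h|_1-c_0\Big)|\psi|^2 .$$
Here and below, the constants are independent of $s$ and of the unit vector $\xi$.

A non-zero Killing field cannot vanish together with its derivative at any point. So $|\hat\xi|+|h|_1\ge\delta$ on $B$ for some $\delta>0$. Put $\varepsilon=\delta/(8d)$ and
$$\zeta=h^*(\varepsilon^2+hh^*)^{-1/2}\,\hat\xi .$$
Then $|\zeta|\le|\hat\xi|$, and
$$\operatorname{div}\zeta\ \ge\ \operatorname{tr}\big(h^*(\varepsilon^2+hh^*)^{-1/2}h\big)-c_1|\hat\xi|\ \ge\ |h|_1-\frac\delta8-c_1|\hat\xi| .$$
Integration by parts gives
$$\frac{3s}4\int_B(\operatorname{div}\zeta)|\psi|^2=-\frac{3s}2\operatorname{Re}\int_B\langle\nabla_\zeta\psi,\psi\rangle\le\|\nabla\psi\|^2+\frac{9s^2}{16}\int_B|\hat\xi|^2|\psi|^2 .$$
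Combining these inequalities, and using $|h|_1\ge\delta-|\hat\xi|$, we obtain
$$\|A_{s\xi}\psi\|^2\ge\int_B\Big(\frac7{16}s^2|\hat\xi|^2-\big(c_1+\tfrac14\big)s|\hat\xi|+\frac{\delta s}8-c_0\Big)|\psi|^2\ge\Big(\frac{\delta s}8-c_2\Big)\|\psi\|^2 .$$
This proves Step 1.

*Step 2. The non-trivial characters of $G$ contribute an even number.*

Let $\mathcal H^\pm_\lambda$ be the space of half-spinor fields of weight $\lambda$. Choose $\xi$ with $\lambda(\xi)=0$ and $|\xi|=s_0$. By Step 1, $A_\xi$ is invertible on $\mathcal H_\lambda^+\oplus\mathcal H_\lambda^-$. So $\mathcal D_B$ has kernels of equal dimension on $\mathcal H_\lambda^+$ and $\mathcal H_\lambda^-$.

The map $J$ commutes with $\mathcal D_B$ and takes $\mathcal H^-_\lambda$ to $\mathcal H^+_{-\lambda}$. Hence $\lambda$ and $-\lambda$ have the same multiplicity in $\ker\mathcal D_B^+$.

*Step 3. The invariant part of $\ker\mathcal D_B^+$ has even dimension.*

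On $\mathcal H_0^+$, consider the complex bilinear forms
$$\omega_\xi(\psi,\varphi)=\int_B\langle A_\xi\psi,J\varphi\rangle .$$
The properties of $J$ give $\omega_{-\xi}(\varphi,\psi)=-\omega_\xi(\psi,\varphi)$.

Choose a number $\Lambda$ larger than $\sup|\hat\xi|$ for all $|\xi|\le s_0$. Let $\mathcal F\subset\mathcal H_0^+$ be the sum of the eigenspaces of $\mathcal D_B^2$ with eigenvalue at most $\Lambda^2$. The form $\omega_0$ is skew on $\mathcal F$, and its null space there is the invariant part of $\ker\mathcal D_B^+$. So it suffices to prove that $\dim\mathcal F$ is even.

For $|\xi|\le s_0$, the block of $A_\xi$ from $\mathcal F^\perp$ to $J\mathcal F^\perp$ is invertible. Eliminating this block, that is, taking the Schur complement, gives a continuous family of bilinear forms $\omega'_\xi$ on $\mathcal F$. These satisfy $\omega'_{-\xi}=-(\omega'_\xi)^t$, and by Step 1 they are non-degenerate for $|\xi|=s_0$.

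If $\dim\mathcal F$ were odd, then $\xi\mapsto\det\omega'_\xi$ would be an odd map from a sphere of dimension at least $2$ to $\mathbb C-\{0\}$. This contradicts the Borsuk–Ulam theorem. ∎

*Proof of Theorem 5.1.* In case (4.0.1), $X$ is spin. Then $J$ makes the kernel and cokernel of $\mathcal D^+$ quaternionic, and the index is even.

In case (4.0.2), $B$ is a closed connected spin orbifold of dimension $4k-2\equiv2\pmod8$. The torus $T/C$ has rank $k\ge3$. It acts effectively on $B$, because $T$ acts freely on a dense open subset of $M$. The result follows from Lemmas 5.2 and 5.3, applied with an invariant metric on $B$. ∎

## 6. Proofs of Theorem A and Corollary C

*Proof of Theorem A.* Let $\Sigma=\partial Q$ with $Q$ parallelizable, and suppose that $\operatorname{rk}(\Sigma)>k$. Then some torus of rank $k+1$ acts effectively on $\Sigma$. By Theorem B, $\sigma_k$ divides $\operatorname{sign}(Q)$. By Theorem 1.1, $\Sigma$ is standard, a contradiction.

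For the lower bound, present $\Sigma$ as a link as in Theorem 1.2. The group $SO(2k-1)$ acts on the variables $z_2,\dots,z_{2k}$. It commutes with the circle action which comes from the weighted homogeneity of the equation. This gives an action of a torus of rank $k$ with finite kernel. The quotient by the kernel is a torus of rank $k$ acting effectively. ∎

*Proof of Corollary C.* Suppose that $\Sigma$ and $\Sigma'=\Sigma\#\partial Q_0$ both admit effective $T^{k+1}$-actions, where $Q_0$ is parallelizable. By Theorem 1.3, $\Sigma$ bounds an admissible manifold $Q$. The boundary connected sum of $Q$ and $Q_0$ is admissible and has boundary $\Sigma'$.

By Theorem B, both signatures are divisible by $\sigma_k$. Hence so is $\operatorname{sign}(Q_0)$. By Theorem 1.1, $\Sigma=\Sigma'$ in $\Theta_{4k-1}$.

Since $Q$ is admissible, the Eells–Kuiper invariant of $\Sigma$ ([EK]) is
$$\pm\frac{\operatorname{sign}(Q)}{\epsilon_k\,2^{2k+1}(2^{2k-1}-1)}\pmod 1 .$$
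This is zero by Theorem B. The last assertion follows from Theorem A, because $\Theta_7=bP_8$ and $\Theta_{11}=bP_{12}$. ∎
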